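\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{pr}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{tm}{Theorem}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\M}{{\overline M}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\Nb}{\overline{\mathcal N}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\HH}{{\mathsf H}}
\newcommand{\ab}{\overline{\alpha}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\AJ}{\operatorname{AJ}}
\newcommand{\Griff}{\operatorname{Griff}}

\begin{document}
\title{Infinitely many nontautological cycles on moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
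\maketitle

\pagestyle{plain}
\setcounter{section}{-1}
\section{Introduction}

Let $M_{g,n}$ be the moduli space of nonsingular $n$-pointed curves of
genus $g$. The $\psi$ and $\kappa$ classes generate the tautological ring
$$R^*(M_{g,n})\subset A^*(M_{g,n}),$$
a finite dimensional subring of the Chow ring with $\Q$-coefficients.
We are interested in how much of the Chow ring lies outside it.

Graber and Pandharipande \cite{GP} describe two sources of nontautological
cycles. Both come from the holomorphic form
$$\omega\in H^{11,0}(\M_{1,11})$$
attached to the cusp form $\Delta$ of weight 12.
\begin{enumerate}
\item[(i)] The form $\omega$ makes $A_0(\M_{1,11})$ infinite dimensional
over $\C$. The cycles involved depend on transcendental parameters and
disappear modulo algebraic equivalence.
\item[(ii)] The locus of bielliptic curves with 10 conjugate pairs is an
explicit nontautological cycle on $M_{2,20}$, defined over $\Q$.
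\end{enumerate}
The second construction has been extended to all but finitely many
$M_{g,n}$ with $g\geq 2$ by van Zelm \cite{vZ}, Arena et al.\ \cite{A},
and Faro and Tamborini \cite{FT}. These cycles are detected in cohomology,
so only finitely many can be shown independent on a given space.

One may therefore hope that finitely many new classes generate the Chow
ring, once we work over $\Qb$ or modulo algebraic equivalence. We show
that this fails in every genus $g\geq2$. Let $\Griff^*$ denote the
Griffiths group of homologically trivial cycles modulo algebraic
equivalence, with $\Q$-coefficients.

\begin{tm}\label{main}
Let $g\geq 2$, $n\geq 10$, and $2g+n\geq 24$. If $g=8$, assume $n\geq 12$.
Then $\Griff^*(M_{g,n})$ is infinite dimensional. In particular, the Chow
ring of $M_{g,n}$ over $\Qb$ is not finitely generated, even modulo
algebraic equivalence.
\end{tm}

The case $M_{2,20}$ of \cite{GP} is included. The cycles are explicit,
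and can be taken inside the bielliptic locus.

We start from complex multiplication cycles
$$z_p\in A^6(\M_{1,11})$$
lying over the elliptic curves $E_p=\C/\Z[\sqrt{-p}]$. They are
homologically trivial and defined over number fields. The following
criterion allows us to move them to other moduli spaces.

\begin{pr}\label{criterion}
There is a set $\PP$, consisting of all but finitely many of the primes
$p\equiv 7 \pmod{120}$, with the following property. Let $\Gamma$ be an
algebraic correspondence of pure codimension from $\M_{1,11}$ to any
$\M_{g,n}$, defined over $\Q$. Suppose $\Gamma(\omega)$ is nonzero in
$H^*(M_{g,n},\C)$. Then:
\begin{enumerate}
\item[(i)] for $p\in\PP$, the cycle $\Gamma(z_p)$ is not algebraically
equivalent to zero on $M_{g,n}$,
\item[(ii)] the image of $A_0(\M_{1,11})$ in the complex Chow ring
$A^*(M_{g,n})$ has uncountable dimension.
\end{enumerate}
\end{pr}

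Schoen \cite{Sc} first used CM cycles to find Griffiths groups of
infinite rank on Kuga--Sato varieties. Our proof of (i) adapts the method
of Bertolini, Darmon, Lilienfeldt, and Prasanna \cite{BDLP,Li}, with an
additional step to remove cycles on the boundary. Part (ii) is the
argument of Bloch and Srinivas \cite{BS}.

The main difficulty is to find correspondences for which
$\Gamma(\omega)$ survives on the open moduli space. Fix integers
$$g\geq 2,\qquad m\geq 0,\qquad n\geq 10+2m .$$
Consider degree $d$ covers $f:C\to E$ of genus 1 curves by $n$-pointed
curves of genus $g$ which identify $m$ pairs of markings. Recording $E$
and the images of 10 further markings gives a correspondence $\Gamma_d$
from $\M_{1,11}$ to $\M_{g,n}$ which raises codimension by $g+m-1$. The
precise definition is in Section \ref{covers}. Let $S_k$ be the space of
cusp forms of weight $k$ for $SL_2(\Z)$, and set
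$$k=2g+2m+10,\qquad s=\dim S_k .$$

\begin{tm}\label{cycles}
The homologically trivial cycles
$$\Gamma_d(z_p)\in A^{g+m+5}(M_{g,n}),\qquad 2\leq d\leq s,\quad p\in\PP,$$
are linearly independent modulo algebraic equivalence. If $s\geq2$, then
$A^{g+m+10}(M_{g,n})$, taken over $\C$, has uncountable dimension.
\end{tm}

The cycle $\Gamma_d(z_p)$ is supported on degree $d$ covers of $E_p$. For
$g\geq 9$ we may take $m=0$, and infinite generation occurs in codimension
$g+5$. Theorem \ref{cycles} is deduced from Proposition \ref{criterion}
and the following result.

\begin{tm}\label{cohom}
The classes $\Gamma_2(\omega),\ldots,\Gamma_s(\omega)$ are linearly
independent in $H^{2g+2m+9}(M_{g,n},\C)$.
\end{tm}

As in \cite{vZ}, we reduce to genus 2 by degenerating to irreducible
nodal curves. There we use an intersection calculation in place of the
K\"unneth criterion of \cite{GP}. Let $\A_2$ be the moduli space of
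principally polarized abelian surfaces, and let $\VV_{b+10,b}$ be the
symplectic local system of highest weight $(b+10,b)$. The surfaces with a
degree $d$ map to an elliptic curve carry $\omega$ to a class
$$\alpha_d\in H^3(\A_2,\VV_{b+10,b})\otimes\C .$$
Write $a_d(f)$ for the Fourier coefficients of a modular form $f$.

\begin{tm}\label{two}
Let $b\geq0$. If a finite sum $\sum_d\lambda_d\alpha_d$ vanishes, then
$$\sum_d\lambda_d\, a_d(f)=0\qquad\text{for all } f\in S_{2b+14}.$$
\end{tm}

By Petersen's calculation \cite{P}, the Hodge structure of $\Delta$ occurs
$\dim S_{2b+14}$ times in the endoscopic cohomology of $\VV_{b+10,b}$.
Theorem \ref{two} constructs that many copies algebraically. For local
systems of highest weight $(a,0)$, such statements were proven by
automorphic methods by Lemma \cite{Le} and Sweeting \cite{Sw}. We need
$b=g+m-2$, and our proof is modelled on the work of Hirzebruch and Zagier
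\cite{HZ}. The fundamental classes of the same loci are related to modular
forms in \cite{GGI}, but we do not use that result.

Our method requires 10 markings, and we do not know whether
$\Griff^*(M_g)$ is infinite dimensional for large $g$. Nor do we answer
the question of \cite{GP} on nontautological classes on $M_g$ of
codimension less than $g-1$.

\section{Covers of elliptic curves}\label{covers}

All moduli spaces are nonsingular Deligne--Mumford stacks defined over
$\Q$. Their coarse spaces are finite quotients of nonsingular varieties
(see \cite{BP} for $\M_{g,n}$), so the usual results on cycles and mixed
Hodge structures apply with $\Q$-coefficients. We extend coefficients to
$\C$ whenever $\omega$ appears.

\subsection{The correspondences}
Let $\A_g$ be the moduli space of principally polarized abelian varieties,
and let $\X_g^j$ be the $j$th fiber power of the universal family. A
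homomorphism $\phi:A\to E$ to an elliptic curve has {\em degree} $d\geq1$
if $\phi\phi^\vee=[d]$. Equivalently, $\phi^*$ multiplies the symplectic
form on $H^1$ by $d$. The stack $\N_{g,d}$ of triples $(A,E,\phi)$ is
nonsingular, and $\N_{g,d}\to\A_g$ is finite and unramified of codimension
$g-1$, see \cite{GL}.

Let $\N^m_{g,d}$ parametrize such triples together with points
$w_1,\ldots,w_{10+m}$ of $A$ satisfying $\phi(w_i)=0$ for $i>10$. There
are maps
$$\X_g^{10+m}\ \xleftarrow{\ \epsilon\ }\ \N^m_{g,d}\
\xrightarrow{\ \mu\ }\ \X_1^{10},$$
where $\mu$ records $(E,\phi(w_1),\ldots,\phi(w_{10}))$ and $\epsilon$ is
finite of codimension $g+m-1$. Set $\Phi^m_{g,d}=\epsilon_*\mu^*$.

Call the first $10+2m$ markings $P_1,\ldots,P_{10},Q_1,Q_1',\ldots,
Q_m,Q'_m$. Define
$$u:M_{g,n}\to\X_g^{10+m}$$
by the Jacobian of $C$ and the points $(2g-2)P_i-K_C$ and $Q_j-Q_j'$. Let
$$\rho:M^{ct}_{1,11}\to\X_1^{10}$$
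be the proper birational map from the moduli space of curves of compact
type which takes the last marking as origin. For a class $\gamma$ on
$\M_{1,11}$, we set
\begin{equation}\label{defgamma}
\Gamma_d(\gamma)|_{M_{g,n}}
=u^*\,\Phi^m_{g,d}\,\rho_*\big(\gamma|_{M^{ct}_{1,11}}\big).
\end{equation}
This operation is induced by the refined pull-back
$(\rho\times u)^![\N^m_{g,d}]$. Its support is proper over $M_{g,n}$, so
it defines a cycle on $\M_{1,11}\times M_{g,n}$. Let $\Gamma_d$ be any
extension to $\M_{1,11}\times\M_{g,n}$ defined over $\Q$.

Let $W$ be the local system $H^1(E)$ on $\A_1$. Under $\rho_*$, the class
$\omega$ becomes the class of
$$\Delta(\tau)\,d\tau\wedge dw_1\wedge\cdots\wedge dw_{10}$$
in the summand $H^1(\A_1,\Sym^{10}W)$ of $H^{11}(\X_1^{10})$. We denote it
again by $\omega$. Since $\Delta$ is a cusp form, $\omega$ has a compactly
supported representative.

\subsection{Degeneration}\label{degen}
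Let $A=T/\Lambda$ be principally polarized of dimension $h+r$, with the
Hermitian metric given by the polarization. Let $e_1,\ldots,e_r$ be a
basis of a primitive isotropic sublattice $I\subset\Lambda$. Then
$$G=T/I^\perp$$
covers $A$, and is an extension by a torus of the principally polarized
abelian variety
$$B=T/(I^\perp+\C I)$$
of dimension $h$. The basis of $\Lambda/I^\perp$ dual to the $e_j$ gives
points $z_1,\ldots,z_r$ of $B$. For a period matrix
$\left(\begin{smallmatrix}\tau&z\\ z^t&\tau'\end{smallmatrix}\right)$,
the variety $B$ has period matrix $\tau$, the $z_j$ are the columns of
$z$, and the lengths of the $e_j$ tend to $0$ as
$\operatorname{Im}\tau'\to\infty$.

\begin{lm}\label{short}
Fix $d$ and a relatively compact open set $O\subset\A_1$. There is
$\eta>0$ with the following property. If all the $e_j$ have length less
than $\eta$ and $E\in O$, then the homomorphisms $\phi:A\to E$ of degree
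$d$ correspond bijectively to the homomorphisms $\chi:B\to E$ of degree
$d$ satisfying
$$\chi(z_1)=\cdots=\chi(z_r)=0 .$$
Corresponding homomorphisms agree on $G$.
\end{lm}

\begin{proof}
The linear map underlying $\phi$ has norm $\sqrt d$. The nonzero lattice
vectors of the curves in $O$ have lengths bounded below. For small $\eta$
we therefore have $\phi(I)=0$. A linear map on $T$ killing $I$ carries
$I^\perp$ into the lattice of $E$ exactly when it defines a homomorphism
$\chi:B\to E$. It carries all of $\Lambda$ there exactly when, in
addition, each $\chi(z_j)$ vanishes. The degrees agree because the
symplectic form on the annihilator of $I$ in $H^1(A)$ is pulled back from
its quotient $H^1(B)$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{cycles}}

\subsection{CM cycles}
Let $p\equiv7\pmod{120}$ be prime, and let $\tau_p=\sqrt{-p}$ in the upper
half plane. Let $\delta_p$ be the difference of the graphs of $\sqrt{-p}$
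and $-\sqrt{-p}$ in $E_p^2$. The signed permutation matrices act on
$\X_1^{10}$. Project the cycle
$$\delta_p\times\delta_p\times\delta_p\times\delta_p\times\delta_p
\quad\text{on}\quad E_p^{10}$$
to the eigenspace of the determinant character, and pull back by $\rho$.
The result is a cycle $z_p$ of codimension 6 on $\M_{1,11}$, supported on
the fiber over $E_p\in\M_{1,1}$.

On the homology of $E^{10}$, this eigenspace is $\Sym^{10}H_1(E)$. It has
no monodromy coinvariants, so $z_p$ is homologically trivial. Over the
upper half plane, we identify a flat section of $\Sym^{10}H_1(E_\tau)$
with the integral of $dw_1\wedge\cdots\wedge dw_{10}$ over it. This is a
polynomial in $\Q[\tau]$ of degree at most 10. The graph of
$\pm\sqrt{-p}$ is spanned by the lattice vectors $(1,\pm\tau)$ and
$(\tau,\mp p)$, with determinant $\mp(\tau^2+p)$. Hence the class of $z_p$
in its fiber is
$$(\tau^2+p)^5,$$
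up to a nonzero rational factor independent of $p$. We scale $z_p$ to
remove the factor.

Since $p\equiv7\pmod 8$, the field $F_p=\Q(\sqrt{-p},j(E_p))$ is the
Hilbert class field of $\Q(\sqrt{-p})$. We will use three facts.
\begin{enumerate}
\item[(a)] The cycle $z_p$ is defined over $F_p$. Complex conjugation
changes the sign of $\delta_p$, hence of $z_p$.
\item[(b)] The Galois extension $F_p/\Q$ is unramified at all primes other
than $p$.
\item[(c)] The Frobenius elements at 3 and 5 have order 2 in
$\Gal(F_p/\Q)$. Indeed, these primes are inert in $\Q(\sqrt{-p})$, and
principal primes split in the Hilbert class field.
\end{enumerate}

\subsection{Abel--Jacobi invariants}
Let $\mathcal R$ be the abelian category of rational mixed Hodge
structures $H$ equipped with actions of an open subgroup of $\Gal(\Qb/\Q)$
on all the spaces $H\otimes\Q_\ell$. Morphisms are required to commute
with some open subgroup. A homologically trivial cycle $z$ of codimension
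$c$ on a nonsingular projective variety $Y$ over $\Qb$ has an invariant
$$\AJ(z)\in\Ext^1_{\mathcal R}\big(\Q,H^{2c-1}(Y)(c)\big),$$
obtained from the homology of $Y$ relative to the support of $z$. The map
$\AJ$ is linear, factors through rational equivalence, and commutes with
correspondences, see \cite[\S9]{J} and \cite{H}.

Let $\HH=H^{11}(\M_{1,11})(6)=H_{11}(\M_{1,11})(-5)$. It has rank 2 and
Hodge types $(5,-6)$ and $(-6,5)$. Its Galois representations are twists
of those attached to $\Delta$ in \cite{D1}. In particular, for a prime $q$
and a Frobenius element $\varphi_q$,
\begin{equation}\label{frob}
\det(\varphi_q^2-1\mid\HH\otimes\Q_\ell)
\end{equation}
is a nonzero rational number independent of $\ell\neq q$. By weights, no
open subgroup fixes a nonzero vector of $\HH\otimes\Q_\ell$.

\begin{lm}\label{aj}
$\AJ(z_p)\neq0$ for all but finitely many $p\equiv7\pmod{120}$.
\end{lm}

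\begin{proof}
Suppose $\AJ(z_p)=\AJ(z_{p'})=0$ with $p<p'$. We show that $p$ is bounded.
Let $Z\subset\M_{1,11}$ be the union of the fibers over $E_p$ and
$E_{p'}$. The positive integers $N_1,N_2,N_3$ below are independent of $p$
and $p'$.

Choose polynomials $f_p$ of degree 9, with denominators bounded
independently of $p$, such that
$$f_p(\tau+1)-f_p(\tau)=(\tau^2+p)^5-\tau^{10}.$$
Transporting cycles in the fibers along the twisted chain
$$[\tau_{p'},\tau_p]\otimes\tau^{10}
+[\tau_p,\tau_p+1]\otimes f_p-[\tau_{p'},\tau_{p'}+1]\otimes f_{p'}$$
gives a class $\gamma\in H_{11}(\M_{1,11},Z)(-5)$ with boundary
$[z_p-z_{p'}]$. By Cauchy's theorem,
\begin{equation}\label{period}
\int_\gamma\omega=\pm(J_p-J_{p'}),\qquad
J_p=\int_{i\infty}^{\tau_p}\Delta(\tau)(\tau^2+p)^5\,d\tau .
\end{equation}
Since $\Delta$ is positive on the imaginary axis,
$$|J_p|=\int_{\sqrt p}^\infty\Delta(iy)(y^2-p)^5\,dy$$
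decreases strictly to 0. So (\ref{period}) is nonzero, and tends to 0 as
$p\to\infty$.

The map $H_{11}(Z)\to H_{11}(\M_{1,11})$ vanishes by Hodge type. Thus
$\HH\oplus\Q\gamma$ is the extension $\AJ(z_p-z_{p'})$. By assumption,
there is $t\in\HH$ such that $\gamma-t$ is a Hodge class fixed by an open
subgroup. As such subgroups have no invariants in $\HH\otimes\Q_\ell$, the
class $\gamma-t$ is fixed by all of $\Gal(\Qb/F_pF_{p'})$. The form
$\omega$ defines an element of $F^{11}H^{11}(\M_{1,11},Z)$, which
annihilates $\gamma-t$. Hence $\int_t\omega=\int_\gamma\omega$.

We now bound the denominator of $t$. Let $\HH_\Z$ and $L$ be the images of
the absolute and relative integral homology of the coarse spaces. Then
$N_1\gamma\in L$ for some $N_1$. The topology of $Z$ does not depend on
$p$ and $p'$, so some $N_2$ kills the torsion of $H_{10}(Z,\Z)$, and
$N_2(L\cap\HH)\subset\HH_\Z$. By (c), for $q=3$ and $q=5$,
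$$(\varphi_q^2-1)t=(\varphi_q^2-1)\gamma\ \in\
(N_1N_2)^{-1}\HH_\Z\otimes\Z_\ell .$$
Apply (\ref{frob}) with $q=3$ for $\ell\neq3$ and with $q=5$ for $\ell=3$.
We find $N_3t\in\HH_\Z$ for some $N_3$. The periods of $\omega$ over
$\HH_\Z$ form a lattice in $\C$, so the nonzero number (\ref{period}) is
bounded away from 0. Therefore $p$ is bounded.
\end{proof}

Let $\PP$ be the set of primes $p\equiv7\pmod{120}$ with $\AJ(z_p)\neq0$.

\subsection{Proof of Proposition \ref{criterion}}
Let $\xi:Y\to\M_{g,n}$ be the disjoint union of the gluing maps onto the
boundary divisors. The stack $Y$ is smooth and proper over $\Z$. The group
$\Gal(\Qb/\Q)$ acts on the cycles of $Y$ modulo homological equivalence
through a finite quotient. This representation embeds in $\ell$-adic
cohomology for every $\ell$, so it is unramified at every prime (see
\cite{BE} for the base change theorem for stacks). By Minkowski's theorem,
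the action is trivial.

Let $p\in\PP$, and suppose $\Gamma(z_p)$ is algebraically trivial on
$M_{g,n}$. For cycles over $\Qb$, algebraic equivalence over $\C$ and over
$\Qb$ coincide. By excision, $\Gamma(z_p)$ is algebraically equivalent on
$\M_{g,n}$ to $\xi_*y$ for a cycle $y$ over $\Qb$. Let $\sigma$ be complex
conjugation. By (a), we may replace $y$ by $(y-\sigma y)/2$, which is
homologically trivial. Thus
$$\Gamma(z_p)=\xi_*y+\Theta(y')\quad\text{in } A^c(\M_{g,n}),$$
where $y'$ is a homologically trivial divisor on a nonsingular projective
curve $Y'$, possibly disconnected, and $\Theta$ is a correspondence.

Let $\overline H$ be the quotient of $H^{2c-1}(\M_{g,n})(c)$ by the images
of $\xi_*$ and $\Theta$. Then $\AJ(z_p)$ is killed by the map induced by
$$\Gamma:\HH\to\overline H .$$
The image of $\xi_*$ vanishes on $M_{g,n}$, and the image of $\Theta$ has
Hodge types $(0,-1)$ and $(-1,0)$. So $\Gamma(\omega)$ is nonzero in
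$\overline H$. Since $\HH$ is irreducible, it embeds in $\overline H$. The
cokernel is pure of weight $-1$ and receives no morphism from $\Q$.
Therefore
$$\Ext^1_{\mathcal R}(\Q,\HH)\to\Ext^1_{\mathcal R}(\Q,\overline H)$$
is injective. This contradicts $p\in\PP$ and proves (i).

If (ii) fails, the image of $A_0(\M_{1,11})$ is countable. Its elements
are then represented by cycles over a countable algebraically closed field
$F\subset\C$. Let $y$ be such a cycle representing the image of a point
generic over $F$, extended to $\M_{g,n}$ by closure. Spreading out the
rational equivalence gives
$$\Gamma=\M_{1,11}\times y+\Gamma'+\Gamma'',$$
where $\Gamma'$ lies over a divisor of $\M_{1,11}$ and $\Gamma''$ lies
over the boundary of $\M_{g,n}$. The first two terms annihilate the
holomorphic 11-form $\omega$. So $\Gamma(\omega)$ vanishes on $M_{g,n}$, a
contradiction. \qed

\subsection{Independence}
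We now derive Theorems \ref{main} and \ref{cycles} from Theorem
\ref{cohom}. Suppose a finite sum
$$\sum_{p\in\PP}\ \sum_{d=2}^s\lambda_{d,p}\,\Gamma_d(z_p),\qquad
\lambda_{d,p}\in\Q,$$
is algebraically trivial on $M_{g,n}$, and fix $p$. By (b) and Minkowski's
theorem, $F_p$ meets the compositum of the other fields $F_{p'}$ only in
$\Q$. So some Galois automorphism acts on $F_p$ as complex conjugation and
fixes the others. By (a),
$$\Big(\sum_{d=2}^s\lambda_{d,p}\Gamma_d\Big)(z_p)$$
is algebraically trivial on $M_{g,n}$. Proposition \ref{criterion}(i) and
Theorem \ref{cohom} force all $\lambda_{d,p}$ to vanish. The last
assertion of Theorem \ref{cycles} is Proposition \ref{criterion}(ii) for
$\Gamma_2$.

We have $s\geq2$ when $g+m=7$ or $g+m\geq9$. Theorem \ref{main} follows by
taking $m=7-g$ for $g\leq7$, $m=1$ for $g=8$, and $m=0$ for $g\geq9$. \qed

\section{Proof of Theorem \ref{cohom}}

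\subsection{The classes $\alpha_d$}\label{alpha}
Let $V$ be the local system $H^1(A)$ on $\A_2$. For $b\geq0$, let
$$\VV=\VV_{b+10,b}\ \subset\ \Sym^{10}V\otimes(\wedge^2V)^{\otimes b}
\ \subset\ V^{\otimes(10+2b)}$$
be the summand of highest weight. Let $\operatorname{pr}$ be the
projection onto $\VV$ which is orthogonal for the pairing
$\langle\,,\rangle$ induced by the symplectic form. Let $o\in\wedge^2W$ be
the class of a point. On $\N_{2,d}$ there is a map of local systems
$$v_\phi:\Sym^{10}W\to\VV,\qquad
v_\phi(w)=\operatorname{pr}\big(\phi^*w\otimes(\phi^*o)^{\otimes b}\big).$$
We write $\epsilon$ and $\mu$ also for the maps from $\N_{2,d}$ to $\A_2$
and $\A_1$, and define
$$\alpha_d=\epsilon_*\,v_\phi(\mu^*\omega)\in H^3(\A_2,\VV).$$
For the rest of the section, set $r=g-2$ and $b=m+r$. Then $k=2b+14$.

\begin{lm}\label{open}
The restrictions of $\alpha_2,\ldots,\alpha_s$ to $M_2\subset\A_2$ are
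linearly independent.
\end{lm}

\begin{proof}
We may assume $s\geq2$. The coefficients $a_1,\ldots,a_s$ are independent
linear forms on $S_k$. By Theorem \ref{two}, the classes
$\alpha_1,\ldots,\alpha_s$ are independent on $\A_2$. They lie in the
lowest weight subspace of $H^3(\A_2,\VV)$, and have Hodge type
$(b+12,b+1)$.

The complement of $M_2$ is the divisor $\Sym^2\A_1$. On $\A_1\times\A_1$
we have, up to Tate twists, the branching rule
$$\VV\cong\bigoplus_{i=0}^{10}\bigoplus_{j=0}^b
\Sym^{10-i+j}W\boxtimes\Sym^{i+j}W .$$
Only $\Sym^{10}W\boxtimes\Q$ and $\Q\boxtimes\Sym^{10}W$ contribute to
$H^1$, and they are exchanged by the symmetry. By the Gysin sequence, the
kernel of restriction to $M_2$ is a quotient of
$$H^1(\A_1,\Sym^{10}W)(-b-1).$$
By the Eichler--Shimura isomorphism, its lowest weight part contains at
most one line of type $(b+12,b+1)$. The class $\alpha_1$ is supported on
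$\Sym^2\A_1$, so it spans this line.
\end{proof}

\subsection{Reduction to genus 2}
Let $N=n+2r$. Call the last $2r$ markings of $M_{2,N}$ by the names
$Q_j,Q_j'$ for $m<j\leq b$. Gluing these pairs gives an immersion
$M_{2,N}\to\M_{g,n}$ with normal bundle
\begin{equation}\label{normal}
\bigoplus_{j=m+1}^bT_{Q_j}\otimes T_{Q'_j}.
\end{equation}
Let $\pi:{\mathcal L}\to M_{2,N}$ be the associated $(S^1)^r$-bundle.
Smoothing the nodes gives a continuous map $\iota:{\mathcal L}\to
M_{g,n}$, which may be taken as close to the boundary stratum as we wish.

Let $\CC^N\supset M_{2,N}$ be the fiber power of the universal curve over
$M_2$. Define $\tilde u:\CC^N\to\X_2^{10+b}$ by the points
$$(2g-2)P_i-K_C-\sum_{j>m}(Q_j+Q_j')\quad(1\leq i\leq10),$$
$$Q_j-Q'_j\quad(1\leq j\leq b).$$
Set $\gamma_d=\tilde u^*\Phi^b_{2,d}(\omega)\in H^{2b+13}(\CC^N)$.

\begin{lm}\label{link}
$\iota^*\Gamma_d(\omega)=\pi^*(\gamma_d|_{M_{2,N}})$.
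\end{lm}

\begin{proof}
Represent $\omega$ by a closed form on $\X_1^{10}$ supported over a
compact subset of a relatively compact open set $O\subset\A_1$. Take
$\eta$ as in Lemma \ref{short}. Let $\mathcal Y$ be the complex orbifold
of data
$$(A,\ e_1,\ldots,e_r,\ w_1,\ldots,w_{10+m}\in G)$$
as in Section \ref{degen}, with $h=2$ and all $e_j$ shorter than $\eta$.
Projecting the $w_i$ to $A$ gives a local isomorphism
$\mathcal Y\to\X_g^{10+m}$. Projecting them to $B$ and adjoining the
points $z_j$ gives a submersion $\mathcal Y\to\X_2^{10+b}$.

By Lemma \ref{short}, the pull-backs of $\N^m_{g,d}$ and $\N^b_{2,d}$ to
$\mathcal Y$ are isomorphic over $O$, compatibly with their maps to
$\X_1^{10}$. Hence $\Phi^m_{g,d}(\omega)$ and $\Phi^b_{2,d}(\omega)$ pull
back to the class of the same current on $\mathcal Y$.

Near the boundary stratum, take the $e_j$ to be the vanishing cycles. The
groups $G$ extend across the boundary, and are the generalized Jacobians
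over the stratum. The line bundles defining $u$ extend as well, since the
curves are irreducible. They therefore lift to sections of $G$ near the
stratum, and $u\circ\iota$ lifts to $\mathcal Y$.

As we approach the stratum, $B$ tends to the Jacobian of the
normalization, and the points $z_j$ tend to the differences of the
branches of the nodes \cite[Chapter III]{F}. The images of the $w_i$ tend
to the pull-backs of the line bundles to the normalization. So the
composition $\mathcal L\to\mathcal Y\to\X_2^{10+b}$ is homotopic to
$\tilde u\circ\pi$. The Lemma now follows from (\ref{defgamma}).
\end{proof}

\subsection{Fiber powers of the universal curve}

\begin{lm}\label{proj}
There is a linear map
$$\Pi:H^{2b+13}(\CC^N)\to H^3(M_2,\VV)$$
which annihilates all multiples of the classes $\psi_i$ and of the
diagonals, and which sends $\gamma_d$ to $\alpha_d|_{M_2}$ for every $d$.
\end{lm}

\begin{proof}
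We have $H^*(M_2)=\Q$ and $H^*(M_2,V)=0$. So $H^*(\CC)=\Q[\psi]/\psi^2$,
and $\psi$ is a multiple of the Weierstrass divisor. Consider the
hyperelliptic involution of the $i$th factor of $\CC^N$. Anti-invariant
classes vanish on its fixed locus, so they are killed by $\psi_i$. The
invariant classes are
$$H^*(\CC^{N-1})\oplus\psi_iH^*(\CC^{N-1}).$$
A product of two anti-invariant classes is invariant and killed by
$\psi_i$, hence divisible by $\psi_i$.

The eigenspace decomposition for all $N$ involutions is therefore
$$H^*(\CC^N)/(\psi_1,\ldots,\psi_N)=\bigoplus_{J\subset\{1,\ldots,N\}}
H^{*-|J|}(M_2,V^{\otimes J}),$$
and summands with overlapping index sets multiply to zero. The class of a
diagonal becomes the symplectic form in $H^0(M_2,V\otimes V)$.

Let $\Pi$ be the projection to the summand indexed by the $10+2b$ markings
$P_i,Q_j,Q'_j$, followed by $\operatorname{pr}$. It kills the multiples of
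the diagonals because $\VV$ does not occur in $V^{\otimes(8+2b)}$.

Multiplication by an integer $e$ in one factor of $\X_2^{10+b}$ acts on
$\Phi^b_{2,d}(\omega)$ by $e$ for the first 10 factors, and by $e^2$ for
the others. So $\Phi^b_{2,d}(\omega)$ is the element
$$\epsilon_*\big(\phi^*\omega\otimes(\phi^*o)^{\otimes b}\big)\in
H^3\big(\A_2,V^{\otimes10}\otimes(\wedge^2V)^{\otimes b}\big)$$
of the Leray decomposition. By functoriality of the Leray spectral
sequence, $\Pi(\gamma_d)$ is computed from the action of $\tilde u^*$ on
the cohomology of the fibers.

We need the component of degree 1 in each of $P_i,Q_j,Q_j'$. The point
$P_i$ occurs only in the $i$th coordinate of $\tilde u$. So the first 10
factors contribute $(2g-2)^{10}$ times the identity of $V^{\otimes10}$.
Each remaining factor contributes, up to sign, the inclusion of
$\wedge^2V$ in the copy of $V\otimes V$ belonging to $Q_j,Q'_j$. Thus
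$\Pi(\gamma_d)$ equals $\alpha_d|_{M_2}$ times a nonzero constant
independent of $d$. We rescale $\Pi$.
\end{proof}

Suppose $\sum_{d=2}^s\lambda_d\Gamma_d(\omega)$ vanishes on $M_{g,n}$. By
Lemma \ref{link}, the class $\gamma=\sum\lambda_d\gamma_d$ vanishes on
$\mathcal L$. Up to homotopy, $\mathcal L$ is the total space of the
bundle (\ref{normal}) over $\CC^N$ with some nonsingular divisors removed,
namely the diagonals and the coordinate hyperplanes. The class $\gamma$
has lowest weight, so it extends to a nonsingular compactification of the
total space. By \cite[Corollaire 8.2.8]{D2}, $\gamma$ is a sum of
push-forwards from the removed divisors.

Restriction to each of these divisors is surjective in cohomology. Hence
$\gamma$ lies in the ideal generated by the diagonals and the classes
$\psi_{Q_j}+\psi_{Q'_j}$. By Lemma \ref{proj}, $\sum\lambda_d\alpha_d$
vanishes on $M_2$. By Lemma \ref{open}, all $\lambda_d$ are zero. \qed

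\section{Proof of Theorem \ref{two}}

\subsection{A partial compactification}
We will pair the $\alpha_d$ with compactly supported classes built from
the same loci. Let
$$U=\A_2\cup D$$
be the partial toroidal compactification by degenerations of torus rank 1.
Near $D$ it has coordinates $\tau$, $z$, and $q'=e^{2\pi i\tau'}$. Up to a
generic stabilizer $\pm1$, which acts trivially on $\VV$, the divisor $D$
is the universal elliptic curve over $\A_1$. Let $j:\A_2\to U$ be the
inclusion, and let $\mathcal V=j_*\VV$ be the underived direct image. Then
$\mathcal V|_D$ is the local system $\VV^{\mathsf T}$ of invariants of the
transvection $\mathsf T$ giving the monodromy about $D$.

Apply Lemma \ref{short} with $h=r=1$. The branches of $\N_{2,d}$ which
approach $D$ while $E$ stays bounded are given by
$$\chi(z)=0,\qquad \chi:E_\tau\to E\ \text{ an isogeny of degree } d .$$
Adding their points with $q'=0$, we obtain a nonsingular surface $\Nb_d$
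and an immersion $\epsilon:\Nb_d\to U$ transverse to $D$. The map
$\mu:\Nb_d\to\A_1$ is proper, since an abelian surface with a
nondegenerating elliptic quotient acquires torus rank at most 1. Along
these branches $\phi^*W$ is fixed by $\mathsf T$. So $v_\phi$ extends to a
map $\mu^*\Sym^{10}W\to\epsilon^*\mathcal V$.

The Hecke operator $T_d$ acts on $H^1_c(\A_1,\Sym^{10}W)$ by summing the
pull-backs along all isogenies of degree $d$ with a given source. Let $x$
and $y$ be the lifts of $\omega$ and $\overline\omega$ on which $T_d$ acts
by $a_d(\Delta)$. Their Poincar\'e pairing $\int\langle x,y\rangle$ is
nonzero. Define
$$\ab_d(x)=\epsilon_*v_\phi(\mu^*x),\qquad
\ab_d(y)=\epsilon_*v_\phi(\mu^*y)\qquad\text{in } H^3_c(U,\mathcal V).$$
The restriction of $\ab_d(x)$ to $\A_2$ is $\alpha_d$. Set
$t_0(d)=d^{\,b+1}a_d(\Delta)$.

\begin{lm}\label{compact}
The class $\ab_d(y)-t_0(d)\,\ab_1(y)$ is the image of a class
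$$\beta_d\in H^3_c(\A_2,\VV).$$
\end{lm}

\begin{proof}
We must show that the restriction to $H^3_c(D,\VV^{\mathsf T})$ vanishes.
Let $\mathsf N$ be the unipotent radical of the parabolic subgroup of
$Sp_4$ belonging to $D$. It is a Heisenberg group, and
$\mathsf N(\Z)/\langle\mathsf T\rangle=\pi_1(E_\tau)$. Consider the Leray
spectral sequence of $D\to\A_1$. Inflation embeds
$H^1(E_\tau,\VV^{\mathsf T})$ in
$$H^1(\mathsf N(\Z),\VV)=H^1(\operatorname{Lie}\mathsf N,\VV)
\cong\Sym^{b+11}W,$$
where the last isomorphism is Kostant's theorem \cite{K}. So the local
system $H^1(E_\tau,\VV^{\mathsf T})$ has no coinvariants, and its $H^2_c$
vanishes. Hence $H^3_c(D,\VV^{\mathsf T})$ embeds in
$H^1_c(\A_1,\mathcal K)$, where $\mathcal K=H^2(E_\tau,\VV^{\mathsf T})$
is the space of coinvariants of $\mathsf N(\Z)$ on $\VV^{\mathsf T}$. By
Zariski density, $\mathsf N(\Q)$ acts trivially on $\mathcal K$.

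By transversality, the image of $\ab_d(y)$ in $H^1_c(\A_1,\mathcal K)$ is
obtained by summing $v_\phi(y)$ over the pairs $(\chi,z)$ with
$z\in\ker\chi$. For each pair,
$$\phi^*=\varsigma\circ\chi^*,$$
where $\varsigma$ is a rational splitting of $V^{\mathsf T}\to
H^1(E_\tau)$. The group $\mathsf N(\Q)$ acts transitively on these
splittings. So the map
$$\overline v:\Sym^{10}H^1(E_\tau)\to\mathcal K,\qquad
w\mapsto\operatorname{pr}\big(\varsigma w\otimes(\varsigma o)^{\otimes b}\big),$$
is independent of $\varsigma$. Since $\chi^*o=d\,o$, the map $v_\phi$
induces $d^{\,b}\,\overline v\circ\chi^*$. There are $d$ points $z$ for
each $\chi$. The image of $\ab_d(y)$ is therefore
$$d^{\,b+1}\,\overline v(T_dy)=t_0(d)\,\overline v(y).\qedhere$$
\end{proof}

\subsection{Intersection numbers}
Let $\phi:A\to E$ and $\phi':A\to E'$ have degrees $d$ and $d'$. Set
$$\theta=\phi'\phi^\vee:E\to E',\qquad\nu=\deg\theta,\qquad W'=H^1(E').$$

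\begin{lm}\label{poly}
There is a homogeneous polynomial $R$ of degree $b$ in two variables,
depending only on $b$, such that $R(1,0)\neq0$ and
$$\langle v_\phi(w),v_{\phi'}(w')\rangle
=R(\nu,dd')\,\langle w,\theta^*w'\rangle$$
for all $w\in\Sym^{10}W$ and $w'\in\Sym^{10}W'$.
\end{lm}

\begin{proof}
The left side makes sense for arbitrary linear maps $\phi^*:W\to V$ and
$\phi'^*:W'\to V$. It is an $Sp(V)$-invariant polynomial of degree $10+2b$
in each. By the first fundamental theorem of invariant theory, it is a
polynomial in the symplectic pairings of the image vectors. These pairings
are $d$, $d'$, and the entries of $\theta^*$.

The expression is also equivariant for $SL(W)\times SL(W')$. By the Cauchy
decomposition of $\Sym^*(W\otimes W')$, it must equal
$\langle w,\theta^*w'\rangle$ times a polynomial in $d$, $d'$, and
$\nu=\det\theta^*$. Comparing degrees, this polynomial is homogeneous of
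degree $b$ in $\nu$ and $dd'$.

To find $R(1,0)$, let the images of $\phi^*$ and $\phi'^*$ be transverse
Lagrangian planes. Then $d=d'=0$ and $\nu\neq0$. If $w$ is a tenth power,
$\phi^*w\otimes(\phi^*o)^{\otimes b}$ is a highest weight vector for some
Borel subgroup, so $\operatorname{pr}$ fixes it. The left side is then
$\langle w,\theta^*w'\rangle\langle\phi^*o,\phi'^*o\rangle^b$, which is not
identically zero.
\end{proof}

Let $\sigma(e)$ be the sum of the divisors of $e\geq1$. Let $\sigma(0)$ be
the degree of the normal bundle of $\Nb_1=\A_1\times\M_{1,1}$ along the
second factor. (It equals $-1/24$, but we will not need the value.) Define
\begin{equation}\label{conv}
c(e)=\sum_{\nu=1}^e a_\nu(\Delta)\,\sigma(e-\nu)\,R(\nu,e).
\end{equation}

\begin{pr}\label{inter}
If $d$ and $d'$ are coprime, then
$$\int_U\langle\ab_d(x),\ab_{d'}(y)\rangle=c(dd')\int\langle x,y\rangle .$$
\end{pr}

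\begin{proof}
Let $e=dd'$. We sum the contributions of the components of
$\Nb_d\times_U\Nb_{d'}$. Over $\A_2$, a point of the fiber product is a
surface $A$ with maps $\phi$ and $\phi'$ as above. The pull-back of the
polarization by
$$(\phi^\vee,\phi'^\vee):E\times E'\to A$$
is the semipositive class
$$\lambda=\begin{pmatrix}d&\theta^\vee\\ \theta&d'\end{pmatrix},$$
of Euler characteristic $e-\nu$. So $0\leq\nu\leq e$. We have $\nu=0$ if
the planes $\phi^*W$ and $\phi'^*W'$ are orthogonal, and $\nu=e$ if they
coincide, and conversely.

Locally, $\N_{2,d}$ is the locus where the primitive part of $\phi^*o$ has
type $(1,1)$. Two such branches are equal if the primitive parts are
proportional, which happens exactly for $\nu=0$ and $\nu=e$. Otherwise
they are transverse, since the tangent space of $\A_2$ is
$\operatorname{Hom}(H^{2,0},H^{1,1}_{\rm prim})$. Near $D$ the branches
are given by torsion values of $z$, so they meet only if they coincide and
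$\nu=e$. The fiber product is therefore nonsingular, and the excess
intersection formula applies. There are three cases.

If $\nu=0$, then $\theta=0$. The contribution vanishes by Lemma
\ref{poly}.

If $0<\nu<e$, then $\lambda$ is a polarization. It has type $(1,e-\nu)$
because $d$ and $d'$ are coprime. To recover $(A,\phi,\phi')$ from
$\theta$, we must choose a maximal isotropic subgroup of
$\ker\lambda\cong(\Z/(e-\nu))^2$. These are the subgroups of order
$e-\nu$, and there are $\sigma(e-\nu)$ of them. So this part of the fiber
product is \'etale of degree $\sigma(e-\nu)$ over the moduli space
$\mathcal T_\nu$ of isogenies $\theta$ of degree $\nu$. We have
$$\int_{\mathcal T_\nu}\langle x,\theta^*y\rangle
=\int\langle x,T_\nu y\rangle=a_\nu(\Delta)\int\langle x,y\rangle .$$
With Lemma \ref{poly}, we obtain the $\nu$th term of (\ref{conv}).

If $\nu=e$, then $\phi$ and $\phi'$ factor through the same quotient
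$A\to E_0$ with connected kernel. Its degree divides $d$ and $d'$, so it
equals 1 and $A$ is a product. An isogeny $\theta$ of degree $dd'$ factors
uniquely as $E\to E_0\to E'$ with degrees $d$ and $d'$. Hence this part of
the fiber product is $\mathcal T_e\times\M_{1,1}$. The excess bundle is
pulled back from the normal bundle of $\Nb_1$. As
$\langle x,\theta^*y\rangle$ has top degree on $\mathcal T_e$, only the
degree $\sigma(0)$ along $\M_{1,1}$ enters. We obtain the last term of
(\ref{conv}).
\end{proof}

\subsection{Hecke eigenvalues}
By an {\em eigensystem} we mean a function of the form
$$t(e)=e^ia_e(f),\qquad e\geq1,$$
where $i\geq0$ and $f$ is either a Hecke eigenform for $SL_2(\Z)$ with
$a_1(f)=1$ or the quasimodular series
$$G_2=-\frac1{24}+\sum_{e\geq1}\sigma(e)q^e .$$
Eigensystems are multiplicative, and $t_0$ is one of them. The following
facts are proven in the Appendix.

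\begin{pr}\label{eigen}
{\ }
\begin{enumerate}
\item[(i)] For every $N\geq1$, distinct eigensystems are linearly
independent as functions on the integers prime to $N$.
\item[(ii)] The function $c$ is a finite linear combination $\sum_tc_t\,t$
of eigensystems. If $t(e)=a_e(f)$ for an eigenform $f\in S_{2b+14}$, then
$c_t\neq0$.
\end{enumerate}
\end{pr}

Suppose $\sum_d\lambda_d\alpha_d=0$. Let $d'$ be prime to all $d$ in the
sum. We pair the relation with the class $\beta_{d'}$ of Lemma
\ref{compact}. By Propositions \ref{inter} and \ref{eigen}(ii),
$$0=\sum_d\lambda_d\big(c(dd')-t_0(d')c(d)\big)
=\sum_{t\neq t_0}c_t\Big(\sum_d\lambda_dt(d)\Big)\big(t(d')-t_0(d')\big).$$
By Proposition \ref{eigen}(i), $c_t\sum_d\lambda_dt(d)=0$ for every
$t\neq t_0$. The series of $t_0$ is a derivative of $\Delta$ and is not
modular. So $\sum_d\lambda_da_d(f)=0$ for every eigenform
$f\in S_{2b+14}$. These span $S_{2b+14}$, and Theorem \ref{two} is
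proven. \qed

\appendix
\section{Proof of Proposition \ref{eigen}}

\subsection{Independence}
For each $\ell$, an eigensystem $t$ has a semisimple $\ell$-adic Galois
representation of dimension 2, unramified away from $\ell$, with Frobenius
traces $t(p)$ \cite{D1}. The characteristic polynomials of Frobenius
determine the values of $t$ at powers of $p$. By Chebotarev's theorem,
applied for two primes $\ell$, distinct eigensystems differ at infinitely
many primes.

Now take a relation $\sum_{i=1}^h\mu_it_i=0$ on the integers prime to $N$,
with all $\mu_i\neq0$ and $h$ minimal over all $N$. Then $h\geq2$, since
$t_i(1)=1$. Choose $p\nmid N$ with $t_1(p)\neq t_2(p)$. By
multiplicativity,
$$\sum_{i=2}^h\mu_i\big(t_i(p)-t_1(p)\big)\,t_i=0$$
on the integers prime to $Np$. This relation is nontrivial and shorter, a
contradiction.

\subsection{The convolution}
Let $\partial=q\,d/dq$ and $k=2b+14$. Write
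$R(\nu,e)=\sum_ir_i\,\nu^ie^{b-i}$, so that $r_b\neq0$. Then
\begin{equation}\label{series}
\sum_{e\geq1}c(e)q^e=\sum_{i=0}^br_i\,\partial^{b-i}(G_2\,\partial^i\Delta)
+\Big(\sigma(0)+\frac1{24}\Big)R(1,1)\,\partial^b\Delta .
\end{equation}
The sum over $i$ is quasimodular of weight $k$. The last term is a
multiple of an eigensystem which does not come from $S_k$. Every
quasimodular form of positive weight is uniquely a sum of iterated
derivatives of modular forms of positive weight and of multiples of $G_2$
\cite[Proposition 20]{Z}. Hence $c$ is a finite combination of
eigensystems.

Modulo derivatives of quasimodular forms, the sum over $i$ in
(\ref{series}) equals $(-1)^br_b\,\Delta\,\partial^bG_2$. Write
$$\Delta\,\partial^bG_2=F_0+\partial F_1,$$
with $F_0$ modular of weight $k$ and $F_1$ quasimodular. It remains to
show that the Petersson product $(F_0,f)$ is nonzero for each eigenform
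$f\in S_k$.

Consider the Eisenstein series
$$E_w(\tau,\zeta)=\sum_{\gamma\in\Gamma_\infty\backslash SL_2(\Z)}
(\operatorname{Im}\tau)^\zeta\big|_w\gamma ,$$
continued analytically in $\zeta$. The isomorphism from quasimodular to
almost holomorphic modular forms \cite[\S5.3]{Z} sends $G_2$ to
$-E_2(\tau,0)/24$, and $\partial$ to the Maass raising operator $\delta$.
The image of $\delta$ is orthogonal to holomorphic cusp forms. Moreover,
$$\delta E_w(\tau,\zeta)=-\frac{w+\zeta}{4\pi}\,E_{w+2}(\tau,\zeta-1).$$
So $(F_0,f)$ is a nonzero multiple of the value at $\zeta=0$ of
$$\big(\Delta\,E_{2b+2}(\,\cdot\,,\zeta-b),\,f\big)
=\frac{\Gamma(\zeta+b+13)}{(4\pi)^{\zeta+b+13}}
\sum_{e\geq1}\frac{a_e(\Delta)\,a_e(f)}{e^{\zeta+b+13}} .$$
Here the equality is Rankin's unfolding for large $\operatorname{Re}\zeta$.

Since $b+13=(k+12)/2$, the Dirichlet series continues to the value
$$\frac6{\pi^2}\,L(1,\Delta\times f)$$
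at $\zeta=0$, where the Rankin--Selberg $L$-function is normalized to have
center $1/2$. As $f\neq\Delta$, this $L$-function is holomorphic at 1. It
has no zeros on the line of real part 1 \cite{Sh}. Hence $(F_0,f)\neq0$.
\qed

\end{document}
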